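\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\para}[1]{\par\bigskip\refstepcounter{subsection}%
 \noindent\textsc{\thesubsection\ #1} --- }
\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\LL{\mathbb{L}}
\def\cG{\mathcal{G}}\def\cD{\mathcal{D}}\def\cX{\mathcal{X}}\def\cA{\mathcal{A}}
\def\fg{\mathfrak{g}}\def\so{\mathfrak{so}}
\def\Gr{\mathrm{Gr}^W}\def\Hom{\mathrm{Hom}}

\title{On the motives of hyper-K\"ahler varieties\\ of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
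The Andr\'e motive of a projective hyper-K\"ahler variety $X$ is expected to be abelian. This has been proved in degree two, and for the known deformation types. Assuming only that $b_2(X)\ge5$, we show that every simple submotive of $H^*(X)$ with $h^{p,q}\ne0$ for some $p\le2$ is abelian. In particular, whatever the dimension of $X$, the motives $H^3(X)$, $H^4(X)$ and $H^5(X)$ are abelian, and Deligne's conjecture on absolute Hodge classes holds for $X$ in codimension two. The proof transports motivated cycles from the singular fibre of a maximal degeneration. To control that fibre, we show that resolving klt singularities changes the cohomology only by motives of positive coniveau.
\end{abstract}

\section{Introduction}

\para{}
Let $X$ be a projective hyper-K\"ahler variety over $\CC$ of dimension $2n$. Thus $X$ is smooth and simply connected, and $H^{2,0}(X)$ is spanned by a symplectic form. Two facts tie $X$ to abelian varieties.
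\begin{enumerate}
\item If $b_2(X)\ge4$, then the motive $H^2(X)$ is \emph{abelian}: it lies in the Tannakian category of Andr\'e motives generated by abelian varieties \cite{An1}.
\item The Hodge structure on the whole of $H^*(X)$ can be obtained from the Kuga--Satake abelian variety of $X$ by tensor constructions \cite{KSV}.
\end{enumerate}
One would like to know that the second fact, like the first, holds for motives.

\para{Question A.}
\begin{quote}\itshape
Is the motive $H^k(X)$ abelian for $k>2$?
\end{quote}
A positive answer is conjectured in \cite{FFZ}. The existing proofs deform $X$ to a variety whose motive can be computed, so they are confined to the known deformation types. In Corollary~\ref{cor-abelian} we answer the question for $k\le5$ and all $X$ with $b_2(X)\ge5$. In the other degrees we answer it for the submotive generated by the $H^{p,q}(X)$ with $p\le2$.

\para{Question B.}
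Deligne \cite{De4} conjectured that all Hodge classes are absolute Hodge. The first open case is codimension two.
\begin{quote}\itshape
Is every Hodge class in $H^4(X)$ absolute Hodge?
\end{quote}
We prove in Corollary~\ref{cor-hodge} that this is so whenever $b_2(X)\ge5$.

\para{Question C.}
An unknown deformation class offers no smooth member whose motive we can compute. It does, however, admit degenerations with maximally unipotent monodromy.
\begin{quote}\itshape
What can be said in general about the motive of the singular fibre of such a degeneration?
\end{quote}
Proposition~\ref{prop-fibre} shows that all its pieces of positive weight have positive coniveau. Hence its Hodge classes of weight at most four are governed by the Lefschetz $(1,1)$ theorem. This is the source of our answers to questions A and B.

\medskip
Corollaries \ref{cor-abelian} and \ref{cor-hodge} combine into the following statement.

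\begin{theorem}\label{main}
Let $X$ be a projective hyper-K\"ahler variety of dimension $2n$ whose Beauville--Bogomolov form represents zero over $\QQ$. (By Meyer's theorem this holds if $b_2(X)\ge5$.)
\begin{enumerate}
\item There is a decomposition of Andr\'e motives $H^*(X)=M\oplus R$, where $M$ is abelian and all Hodge types $(p,q)$ of $R$ satisfy $3\le p,q\le 2n-3$.
\item The motive $H^k(X)$ is abelian for $k\le5$ and for $k\ge4n-5$. So is the transcendental part of $H^6(X)$.
\item If $\dim X=4$, then $H^*(X)$ is abelian. If $\dim X=6$, then $R$ consists of Hodge classes in $H^6(X)$ that are annihilated by $H^2(X)$.
\item Every Hodge class of codimension two on $X$, or on a power of $X$, is motivated and hence absolute Hodge.
\end{enumerate}
\end{theorem}

The full conjecture asserts that one can take $R=0$. We do not prove this for $n\ge3$.

\para{Plan of the text.}
Section~\ref{sec-known} reviews earlier work and states the facts about motives and hyper-K\"ahler varieties that we use. Section~\ref{sec-klt} compares a klt variety with its resolutions. Section~\ref{sec-deg} answers question~C, for any family with trivial canonical bundle. Section~\ref{sec-hk} returns to hyper-K\"ahler varieties and proves Theorem~\ref{main}.

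\section{On the motives of hyper-K\"ahler varieties}\label{sec-known}

\para{}
Soldatenkov \cite{So2} and Floccari, Fu and Zhang \cite{FFZ} proved that the varieties of the known deformation types have abelian motives. They also showed that this property is invariant under deformation. See \cite[\S13]{FF} for a recent account. For an arbitrary deformation type, Tang and Zou \cite{TZ} and Ito and Zou \cite{IZ} treat the Mumford--Tate conjecture. That conjecture concerns the $\ell$-adic monodromy group, which is a subgroup of the motivic Galois group, and it is not known to imply a positive answer to question A or~B.

Minimal models of hyper-K\"ahler degenerations were studied by Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}. Soldatenkov \cite{So1} showed that maximally unipotent degenerations exist when $b_2\ge5$, and that their limit mixed Hodge structures are of Hodge--Tate type. Our contribution is to extract motivic information from such a degeneration and carry it to the smooth fibres.

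\para{Motives.}\label{motives}
Varieties are over $\CC$, and cohomology has rational coefficients unless indicated otherwise. A \emph{motive} is an Andr\'e motive \cite{An2}. Motives form a semisimple Tannakian category, and we write $\cG$ for its Tannaka group with respect to Betti cohomology. For $Y$ smooth and projective, a class in $H^{2i}(Y)(i)$ is \emph{motivated} if and only if it is fixed by $\cG$. Algebraic classes are motivated, and motivated classes are absolute Hodge. In an abelian motive every Hodge class is motivated \cite[th\'eor\`eme~0.6.2]{An2}.

Let $\cD\subset\cG(\CC)$ be the subgroup that acts trivially on all abelian motives. It is the group of complex points of a normal $\QQ$-subgroup of $\cG$. For a motive $M$, the space $(M\otimes\CC)^{\cD}$ is the complexification of the largest abelian submotive of $M$. Since $\QQ(1)$ is abelian, Tate twists do not affect the action of $\cD$. This group plays the role of the defect group of \cite{FFZ}.

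\para{Singular varieties.}\label{singular}
If $Z$ is a projective variety, possibly reducible, and $Z'\subset Z$ is closed, then $H^k(Z,Z')$ is a Nori motive. Pull-backs, cup products and connecting maps are morphisms of Nori motives. The weight filtration is motivic, and $\Gr$ is an exact tensor functor from Nori motives to Andr\'e motives; see \cite[\S6]{Ar} and \cite[\S10.2]{HM}. By resolution of singularities and induction on the dimension, $\Gr_aH^k(Z)$ is a direct summand of $H^a(Y)$ for some smooth projective $Y$, not necessarily connected.

Deligne's bigrading identifies $H^*(Z,\CC)$ with $\Gr H^*(Z)\otimes\CC$, compatibly with pull-backs and cup products. In this way $\cG(\CC)$ acts on $H^*(Z,\CC)$ by automorphisms of graded algebras, functorially in $Z$.

\para{The Lie algebra action.}\label{llv}
Let $X$ be hyper-K\"ahler of dimension $2n$, with Beauville--Bogomolov form $(\ ,\ )$. We use the following results of Verbitsky \cite{Ve} and Looijenga and Lunts \cite{LL}.
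\begin{enumerate}
\item The map $\mathrm{Sym}^nH^2(X)\to H^{2n}(X)$ is injective.
\item The Lie algebra generated by the Lefschetz operators of classes in $H^2(X)$ and their dual operators contains a canonical copy of $\so(H^2(X))$. It depends only on the graded ring $H^*(X)$, preserves degrees, and acts on $H^2(X)$ in the standard way.
\item The operator that acts by $(p-q)/2$ on every $H^{p,q}(X)$ lies in $\so(H^2(X))\otimes\CC$.
\end{enumerate}
Assume that $b_2(X)\ge4$. An element $g\in\cD$ is a graded algebra automorphism of $H^*(X,\CC)$, and it is the identity on $H^2(X,\CC)$ by \cite{An1}. So it commutes with all Lefschetz operators and their duals. Therefore \emph{$g$ commutes with $\so(H^2(X))$}.

\para{Kuga--Satake families.}\label{ks}
Assume that $b_2(X)\ge4$, and let $h$ be an ample class on $X$. There is a smooth projective polarised family $\cX\to B$ of hyper-K\"ahler varieties over a smooth connected quasi-projective base, which has $(X,h)$ as a fibre and whose period map is dominant \cite[\S3]{An1}. For $b\in B$ put
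\[
 Q_b=h^\perp\subset H^2(X_b),\qquad \fg_b=\so(Q_b).
\]
After a finite \'etale cover of $B$, the monodromy of $Q_b$ lifts to a torsion-free arithmetic subgroup of $\mathrm{Spin}(Q_b)$, and there is a polarised abelian scheme $\cA\to B$ such that $S_b=H^1(A_b)$ is the even Clifford algebra $C^+(Q_b)$. The monodromy and $\fg_b$ act on $S_b$ by left multiplication. See \cite[\S\S4--6]{De2} and \cite[\S5]{An1}.

The actions of $\fg_b$ on $S_b$ and on $H^*(X_b)$ are compatible with parallel transport. The operator in item~3 of \S\ref{llv} kills $h$, so it is an element $\theta_b\in\fg_b\otimes\CC$. By the definition of the Kuga--Satake structure, $\theta_b$ acts by $(p-q)/2$ on $S_b^{p,q}$ as well.

\section{Motives of klt varieties}\label{sec-klt}

\para{}
We will answer question~C on a minimal model of the degeneration. Such a model is singular, and we must know that its singularities do no harm. A normal variety $Z$ is \emph{of klt type} if $(Z,\Delta)$ is klt for some boundary $\Delta$.

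\begin{definition}
A motive of weight $a$ has \emph{positive coniveau} if it is a direct summand of $H^{a-2}(Y)(-1)$ for some smooth projective $Y$, not necessarily connected. A Nori motive has positive coniveau if all its weight-graded pieces do. A morphism $f\colon Y\to Z$ of projective varieties is an \emph{$\LL$-equivalence} if the kernel and cokernel of $f^*\colon H^k(Z)\to H^k(Y)$ have positive coniveau for all $k$.
\end{definition}

\para{}\label{excision}
Nori motives of positive coniveau form a Serre subcategory, and they have no part of weight zero. So if two of $f$, $f'$ and $f\circ f'$ are $\LL$-equivalences, then so is the third.

Suppose that $f\colon Y\to Z$ is an isomorphism over the complement of a closed subset $Z'$, and put $Y'=f^{-1}(Z')$. Then $H^*(Z,Z')\cong H^*(Y,Y')$. By the five lemma in the quotient category, \emph{$f$ is an $\LL$-equivalence if and only if $Y'\to Z'$ is one}.

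\begin{lemma}\label{lem-rc}
Let $f\colon Y\to Z$ be a surjective morphism of connected smooth projective varieties whose general fibre is rationally connected (possibly a point). Then $f$ is an $\LL$-equivalence.
\end{lemma}

\begin{proof}
This is the argument of Bloch and Srinivas \cite{BS}. Let $\eta\in\mathrm{CH}^{\dim Y-\dim Z}(Y)_\QQ$ have degree one on the general fibre. Since $f_*(\eta\cup f^*\beta)=\beta$, the map $f^*$ is injective. Consider the correspondence
\[
 \Gamma=[\Delta_Y]-(f\times f)^*[\Delta_Z]\cdot\mathrm{pr}_2^*\eta .
\]
For general $y\in Y$, the cycle $\Gamma_*[y]$ has degree zero and is supported on a rationally connected fibre, so it vanishes. Hence $\Gamma$ is rationally equivalent to a $\QQ$-cycle supported on $D\times Y$, for some divisor $D$. Thus $\Gamma^*\alpha=\alpha-f^*f_*(\eta\cup\alpha)$ lies in the Gysin image of $H^{k-2}(\tilde D)(-1)$ for every $\alpha\in H^k(Y)$, where $\tilde D$ is a resolution of $D$. So this motive surjects onto the cokernel of $f^*$.
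\end{proof}

The next proof follows a cohomological invariant through the minimal model program. This is done for dual complexes in \cite{dFKX} and for Witt vector cohomology in \cite{GNT}. Scaling by an exceptional divisor with linearly independent coefficients is a device of Koll\'ar \cite{Ko2}.

\begin{theorem}\label{thm-klt}
Let $Z$ be a projective variety of klt type. Then every projective resolution $Y\to Z$ is an $\LL$-equivalence.
\end{theorem}

\begin{proof}
Any two resolutions are dominated by a third, so by Lemma~\ref{lem-rc} it suffices to treat one. We use induction on $d=\dim Z$, the case $d\le1$ being trivial.

\smallskip\noindent\emph{Step 1: a consequence of the induction hypothesis.}
Let $(E,\Gamma)$ be a projective klt pair with $\dim E<d$. Let $\psi\colon E\to E'$ be a surjection with connected fibres onto a projective variety, such that $-(K_E+\Gamma)$ is $\psi$-ample. We claim that $\psi$ is an $\LL$-equivalence.

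The finite part of the Stein factorisation is a homeomorphism, so we may assume that $E'$ is normal. After a small perturbation $\Gamma$ has rational coefficients. By adding a general effective divisor to $\Gamma$ we obtain a klt pair whose log canonical class is $\QQ$-linearly a pull-back from $E'$. So $E'$ is of klt type \cite[theorem~0.2]{Am}. The general fibre of $\psi$ is klt log Fano, hence rationally connected \cite{Zh}. Choose compatible resolutions of $E$ and $E'$. Both are $\LL$-equivalences by induction, and the map between them is one by Lemma~\ref{lem-rc}. The claim follows.

\smallskip\noindent\emph{Step 2: a chain of models.}
Let $(Z,\Delta_Z)$ be klt, with $\Delta_Z$ a $\QQ$-divisor. Choose a log resolution $\pi\colon Y\to Z$ that is a composition of blow-ups with centres lying over a subset of codimension at least two. Let $E_1,\dots,E_r$ be its exceptional divisors. They support a $\pi$-ample divisor. As ampleness is an open condition, there is a $\pi$-ample $\RR$-divisor $L=-\sum l_iE_i$ whose coefficients $l_i>0$ are linearly independent over $\QQ$. Put $\Delta=\pi_*^{-1}\Delta_Z+\sum E_i$. Then
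\[
 K_Y+\Delta=\pi^*(K_Z+\Delta_Z)+\sum a_iE_i,\qquad a_i\in\QQ_{>0}.
\]
For $s>0$ define
\[
 D_s=\sum(a_i-sl_i)E_i\ \sim_{\RR,Z}\ K_Y+\Delta+sL .
\]
The divisor $\Delta+sL$ is $\RR$-linearly equivalent over $Z$ to a klt boundary. By \cite{BCHM}, $D_s$ has an ample model $Y_s$ over $Z$, and $Y\dashrightarrow Y_s$ is a $D_s$-non-positive birational contraction. For small $s$ the divisor $D_s$ is effective and exceptional, so $Y_s=Z$. For large $s$ it is $\pi$-ample, so $Y_s=Y$.

By \cite[corollary~1.1.5 and theorem~3.9.1]{BCHM}, the model $Y_s$ is locally constant outside finitely many values of $s$. Let $s_0$ be such a value, and let $Y_+$ and $Y_-$ be the models for $s$ slightly larger and slightly smaller than $s_0$. There are birational morphisms over $Z$
\[
 Y_+\xrightarrow{\ \varphi_+\ }Y_{s_0}\xleftarrow{\ \varphi_-\ }Y_- ,
\]
and $D_{s_0}$ on $Y_\pm$ is the pull-back of $D_{s_0}$ on $Y_{s_0}$. Here and below a divisor on $Y$ and its push-forwards have the same name. It suffices to show that $\varphi_+$ and $\varphi_-$ are $\LL$-equivalences. Fix a sign, write $\varphi=\varphi_\pm$, and assume that $\varphi$ is not an isomorphism.

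\smallskip\noindent\emph{Step 3: some $E_j$ is negative on all curves contracted by $\varphi$.}
On $Y_\pm$ the divisor $D_s$ is $\RR$-Cartier for $s$ in an interval, so $L$ is $\RR$-Cartier. Since the $l_i$ are linearly independent, each $E_i$ is $\QQ$-Cartier. From $D_s-D_{s_0}=(s-s_0)L$ we see that $\pm L$ is $\varphi$-ample.

To a contracted curve $\gamma$ attach the vector $v=(E_i\cdot\gamma)_i\in\QQ^r$. We have $a\cdot v=s_0\,(l\cdot v)$. This number is non-zero, and its sign does not depend on $\gamma$. If $w$ is the vector of another contracted curve, then the rational vector $(a\cdot w)v-(a\cdot v)w$ is orthogonal to $l$, and is therefore zero. So $w$ is a positive multiple of $v$, and it is enough to find a negative entry of $v$.

On $Y_+$ we have $l\cdot v=-L\cdot\gamma<0$, which gives one. On $Y_-$ the divisor $D_s$ is ample and exceptional over $Z$ for some $s<s_0$. By the negativity lemma, $a_i\le sl_i<s_0l_i$ for every $i$ such that $E_i\ne0$ on $Y_-$. So in the relation $\sum(s_0l_i-a_i)v_i=0$ every non-zero $v_i$ has a positive coefficient. Since $v\neq0$, it has a negative entry.

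\smallskip\noindent\emph{Step 4: conclusion.}
The fibres of $\varphi$ are connected, and by step~3 those of positive dimension lie in $E_j$. Hence $\varphi^{-1}(\varphi(E_j))=E_j$, and $\varphi$ is an isomorphism outside $E_j$. By \S\ref{excision} it suffices to show that step~1 applies to $E_j\to\varphi(E_j)$.

Take a small $\epsilon>0$. On $Y$ choose general effective divisors with small coefficients
\[
 L'\sim_{\RR,Z}L,\qquad
 L''\sim_{\RR,Z}(s_0-\epsilon)L+\epsilon\sum_{i\ne j}E_i ;
\]
this is possible because both classes are $\pi$-ample. Put
\[
 \Theta=\pi_*^{-1}\Delta_Z+(1-\epsilon)\sum_{i\ne j}E_i+\epsilon L'+L''.
\]
The pair $(Y,E_j+\Theta)$ is log smooth with $\lfloor\Theta\rfloor=0$, and $K_Y+E_j+\Theta\sim_{\RR,Z}D_{s_0}$. The map $Y\dashrightarrow Y_\pm$ is $D_{s_0}$-non-positive, so it does not decrease discrepancies, and it does not contract $E_j$. Thus $(Y_\pm,E_j+\Theta)$ is plt, and its log canonical class is numerically trivial over $Y_{s_0}$.

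Now put $\Theta'=\Theta\mp\delta L'$ with $0<\delta\ll\epsilon$. Then $(Y_\pm,E_j+\Theta')$ is still plt, and $-(K_{Y_\pm}+E_j+\Theta')$ is $\varphi$-ample. By adjunction \cite[\S4.1 and theorem~4.16]{Ko1}, $E_j$ is normal and $(E_j,\mathrm{Diff}_{E_j}\Theta')$ is klt, with log canonical class anti-ample over $\varphi(E_j)$. So step~1 applies.
\end{proof}

\section{Motives of maximal degenerations}\label{sec-deg}

This section deals with question~C. We first define an action of $\cG(\CC)$ on the classes that are invariant under local monodromy. We then compute part of this action for a maximal degeneration.

\para{}\label{models}
Let $\bar C$ be a smooth projective curve, $C\subset\bar C$ a dense open subset, and $0\in\bar C\setminus C$. Fix $t\in C$ close to $0$, and let $T$ be the local monodromy around $0$. A \emph{model} of a smooth projective family over $C$ is an extension $\bar Z\to\bar C$ with $\bar Z$ smooth and projective. We write $Z_0$ for the reduced fibre over $0$.

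The specialisation map $\mathrm{sp}\colon H^*(Z_0)\to H^*(Z_t)$ is a ring homomorphism, and it is a morphism of mixed Hodge structures when the target has the limit structure. By the decomposition theorem and the local invariant cycle theorem \cite[\S6.2]{BBD}, its image is $H^*(Z_t)^T$ and its kernel is the image of
\[
 H^*_{Z_0}(\bar Z)\to H^*(\bar Z)\to H^*(Z_0).
\]
The image of the first arrow is the Gysin image of the cohomology of a resolution of $Z_0$ \cite[corollaire~8.2.8]{De3}, so it is a submotive. Hence the kernel of $\mathrm{sp}\otimes\CC$ is stable under the action of \S\ref{singular}.

An element $g\in\cG(\CC)$ therefore defines two operators. The first, $g_t$, acts on $H^*(Z_t,\CC)$ and comes from the motive of $Z_t$. The second, $g_0$, acts on $H^*(Z_t,\CC)^T$ and comes from the motive of $Z_0$. We do not claim that they agree in general.

\begin{lemma}\label{lem-two}
\begin{enumerate}
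\item The operator $g_0$ is compatible with cup products and with pull-back along morphisms of models.
\item If $\alpha\in H^*(Z_t,\CC)$ is invariant under $\pi_1(C,t)$, then $g_0\alpha=g_t\alpha$.
\item If $g\in\cD$, then $g_0$ is the identity on $H^1(Z_t,\CC)^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item~1 follows from \S\ref{singular}. In item~2, the class $\alpha$ is the restriction of some $\bar\alpha\in H^*(\bar Z,\CC)$ by the theorem of the fixed part \cite[th\'eor\`eme~4.1.1]{De1}. Both $g_0\alpha$ and $g_t\alpha$ are the restriction of $g\bar\alpha$. For item~3, the graded pieces of $H^1(Z_0)$ are summands of $H^0$ or $H^1$ of smooth projective varieties, so they are abelian motives.
\end{proof}

\begin{proposition}\label{prop-fibre}
Let $\cX\to C$ be a smooth projective family of connected $d$-folds with trivial canonical bundle. Assume that it has semistable reduction at $0$, and that $W_0H^d(X_t)\ne0$ for the limit mixed Hodge structure. Then it has a model $\bar X$ such that $\Gr_aH^k(X_0)$ has positive coniveau for all $k$ and all $a>0$.
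\end{proposition}

\begin{proof}
Run the semistable minimal model program over $C\cup\{0\}$ \cite[theorem~1.1]{Fu}. It modifies only the fibre over $0$, since the other fibres contain no $K$-negative curves. It produces a projective family $Y$ with reduced fibre $Y_0$, such that $(Y,Y_0)$ is dlt and $K_Y+Y_0$ is $\QQ$-linearly trivial over the base. In particular $Y$ is klt.

Complete $Y$ to a projective variety $\bar Y\to\bar C$ that is smooth outside $Y_0$. Let $\bar X\to\bar Y$ be a projective resolution that is an isomorphism outside $Y_0$. By Theorem~\ref{thm-klt} and \S\ref{excision}, the map $X_0\to Y_0$ is an $\LL$-equivalence. So it suffices to prove the assertion for $Y_0$.

For a non-empty set $I$ of components of $Y_0$, let $Y_I$ be their intersection. We call the connected components of the $Y_I$ \emph{strata}. By \cite[theorems~4.16 and~4.19]{Ko1} they are the log canonical centres of $(Y,Y_0)$, and a stratum $\Sigma\subset Y_I$ is normal of dimension $d+1-|I|$. Adjunction gives a dlt pair $(\Sigma,\Delta_\Sigma)$ with $K_\Sigma+\Delta_\Sigma\sim_\QQ0$, whose log canonical centres are the smaller strata in $\Sigma$. In particular $\Sigma$ is of klt type.

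We claim that some stratum is a point. The space $W_0H^d(X_t)$ is $T$-invariant and non-zero. Since $\mathrm{sp}$ is strict, $W_0H^d(X_0)\ne0$, and so $W_0H^d(Y_0)\ne0$. On the other hand, Theorem~\ref{thm-klt} gives $W_0H^q(\Sigma)=0$ for $q>0$. The Mayer--Vietoris spectral sequence now shows that $Y_I\ne\emptyset$ for some $I$ with $|I|=d+1$. This proves the claim.

The minimal log canonical centres in the connected fibre $Y_0$ are birational to each other \cite[theorem~4.40]{Ko1}, so all of them are points. A projective dlt pair with $K+\Delta\sim_\QQ0$ and a zero-dimensional log canonical centre is rationally connected \cite[\S18 and proposition~19]{KX}. Thus every stratum $\Sigma$ is rationally connected. By Theorem~\ref{thm-klt} and Lemma~\ref{lem-rc}, $H^q(\Sigma)$ has positive coniveau for $q>0$.

The intersection of two unions of strata is a union of strata. The Mayer--Vietoris sequence, with induction on the number of strata, now gives the assertion for every union of strata, and in particular for $Y_0$.
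\end{proof}

\begin{corollary}\label{cor-fixed}
Take the model of Proposition~\ref{prop-fibre}, and let $0\le c\le2$. Let $x\in H^k(X_t)^T$ be a rational class that lies in $W_{2c}\cap F^c$ for the limit mixed Hodge structure. Then $g_0x=x$ for all $g\in\cD$.
\end{corollary}

\begin{proof}
The class $x$ defines a morphism of mixed Hodge structures from $\QQ(-c)$, so it has type $(c,c)$ for Deligne's bigrading. Its image in $\Gr_{2c}(H^k(X_t)^T)$ is a Hodge class. By semisimplicity this image lifts to a Hodge class $y\in\Gr_{2c}H^k(X_0)$.

The motive $\Gr_{2c}H^k(X_0)$ is a summand of some $H^0(Y)$ if $c=0$, and of some $H^{2c-2}(Y)(-1)$ if $c\in\{1,2\}$, with $Y$ smooth and projective. By the Lefschetz $(1,1)$ theorem $y$ is motivated, so $g$ fixes it. Under the identification of \S\ref{singular}, $y$ becomes an element of $H^k(X_0,\CC)$ of type $(c,c)$. Its specialisation is $x$, since $\mathrm{sp}$ respects the bigradings.
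\end{proof}

\section{Motivated cycles on hyper-K\"ahler varieties}\label{sec-hk}

We now come to questions A and B. We keep the notation of \S\ref{ks}, and we drop the index $b$ when a fibre is fixed. The idea is to write the classes of lowest limit weight in $H^k(X_t)$ in terms of weight-zero classes of the Kuga--Satake variety. For such classes the operators $g_t$ and $g_0$ can be compared.

\para{}\label{level}
Let $m=\dim Q\ge3$. Call $\theta\in\fg\otimes\CC$ a \emph{K3 element} if it is semisimple with eigenvalues $1,0,\dots,0,-1$ on $Q\otimes\CC$. By Witt's theorem all K3 elements are conjugate under $\mathrm{SO}(Q\otimes\CC)$. They act on $S\otimes\CC$ with eigenvalues $\pm\frac12$, and we write $S(\theta)$ for the eigenspace of $\frac12$.

The \emph{level} $\ell(V)$ of an irreducible representation $V$ of $\fg\otimes\CC$ is twice the largest eigenvalue of a K3 element on $V$. The element $\theta_b$ is a K3 element. So if $V\subset H^k(X_b,\CC)$, then the smallest $p$ with $V^{p,k-p}\ne0$ is $(k-\ell(V))/2$.

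\begin{lemma}\label{lem-rep}
Let $V$ be irreducible of level $j$, and let $\theta$ be a K3 element. Then $V$ occurs in the subrepresentation of $S^{\otimes j}\otimes\CC$ generated by $S(\theta)^{\otimes j}$.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra containing $\theta$ and positive roots for which $\theta$ is dominant. The level is then additive in the highest weight. The fundamental representations are of two kinds. The spin or half-spin representations have level~$1$ and occur in $S\otimes\CC$. The others are exterior powers of $Q\otimes\CC$; they have level~$2$ and occur in $S^{\otimes2}\otimes\CC$. A tensor product of highest weight vectors therefore generates a copy of $V$ in $S^{\otimes j}\otimes\CC$. This vector has eigenvalue $j/2$ for $\theta$, so it lies in $S(\theta)^{\otimes j}$.
\end{proof}

\para{}\label{homs}
For $0\le j\le k\le4n$ consider the local system on $B$ with fibres
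\[
 U^{j,k}_b=\Hom_{\fg_b}\bigl(S_b^{\otimes j},H^k(X_b)\bigr).
\]
Its elements commute with $\theta_b$. So it vanishes if $k-j$ is odd, and otherwise it consists of morphisms of Hodge structures of bidegree $(c,c)$, where $c=(k-j)/2$. A local system of Hodge classes in a polarised integral variation has finite monodromy. After a finite \'etale cover of $B$, we assume from now on that all $U^{j,k}$ are constant.

Let $\omega$ be the class of a point on $A_b^j$. We regard $S_b^{\otimes j}$ as a K\"unneth summand of $H^j(A_b^j)$. By Poincar\'e duality, an element $\xi\in U^{j,k}$ corresponds to a class $\tilde\xi\in H^*(A_b^j\times X_b)$, depending flatly on $b\in B$, such that
\begin{equation}\label{eq-cup}
 \tilde\xi\cup u=\omega\cup\xi(u)\qquad\text{for all }u\in S_b^{\otimes j}.
\end{equation}
Pull-backs to the product are omitted from the notation. An element $g\in\cD$ fixes $u$ and $\omega$. Writing $g_b$ for its action on the fibres over $b$, we get
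\begin{equation}\label{eq-g}
 (g_b\tilde\xi)\cup u=\omega\cup g_b(\xi(u)).
\end{equation}

The next result is a form of the deformation invariance proved in \cite{So2,FFZ}, which rests on Andr\'e's deformation principle \cite[th\'eor\`eme~0.5]{An2}. We include the short argument, because we need it for one Hodge component at a time.

\begin{proposition}\label{prop-flat}
Let $g\in\cD$. If $g_b$ is the identity on $H^{p,q}(X_b)$ for one $b\in B$, then it is so for all $b\in B$.
\end{proposition}

\begin{proof}
By the theorem of the fixed part, $\tilde\xi$ is the restriction of a class on a smooth projective compactification of $\cA^j\times_B\cX$. Applying $g$ to that class shows that $g_b\tilde\xi$ depends flatly on $b$. By \eqref{eq-g}, the class $g_b(\xi(u))$ is flat whenever $u$ is a local flat section. The classes $\xi(u)$ span $H^*(X_b,\CC)$ by Lemma~\ref{lem-rep}, so $g_b$ is a flat endomorphism of $H^*(X_b,\CC)$.

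The image of $g_b-1$ is thus a local system. It is preserved by the Hodge projectors, since $g_b$ commutes with $\theta_b$ by \S\ref{llv}. These projectors vary continuously, so their ranks on this local system are constant.
\end{proof}

\begin{lemma}\label{lem-pol}
If $H^2(X)$ contains a non-zero isotropic vector, then some fibre $X_b$ has an ample class $h'$ such that $h'^\perp$ contains a non-zero rational isotropic vector.
\end{lemma}

\begin{proof}
The signature of $H^2(X)$ is $(3,b_2-3)$, so $b_2\ge4$ and \S\ref{ks} applies. The Noether--Lefschetz locus is dense in the period domain, and the period map is dominant. So there are $b\in B$ and a non-zero $v\in\mathrm{NS}(X_b)\cap Q_b$. The space $Q_b\otimes\RR$ is indefinite, hence spanned by isotropic vectors. Choose one, $e_0$, with $(v,e_0)\ne0$.

Rational isotropic vectors are dense in the isotropic cone of $H^2(X_b,\RR)$, because one exists. Take such a vector $e$ close to $e_0$. Then
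\[
 h'=h-\frac{(h,e)}{(v,e)}\,v\in\mathrm{NS}(X_b)\otimes\QQ
\]
is orthogonal to $e$. It is close to $h$, and therefore ample.
\end{proof}

\begin{lemma}\label{lem-curve}
Assume that $Q$ contains a non-zero isotropic vector. Then there are $C$, $0$ and $t$ as in \S\ref{models}, and a morphism $C\to B$, with the following properties.
\begin{enumerate}
\item The pull-back of $\cX$ satisfies the hypotheses of Proposition~\ref{prop-fibre}.
\item One has $S_t^T=W_0S_t$, and $S_t^T\otimes\CC=S_t(\theta)$ for some K3 element $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compare \cite{So1}. The period map sends $B$ dominantly to an arithmetic quotient of the period domain, and it is algebraic \cite{Bo}. An isotropic line in $Q$ defines a zero-dimensional cusp of the Baily--Borel compactification. Choose $C\to B$ and a puncture $0$ at which the periods tend to this cusp. After a finite base change, $\cX$ has semistable reduction at $0$ and $T\in\mathrm{Spin}(Q_t)$ is unipotent. Put $N=\log T\in\fg_t$.

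By the nilpotent orbit theorem \cite{Sc}, the limit of the periods is an interior point if $N=0$, and it lies on a one-dimensional boundary component if $N\ne0=N^2$ on $Q_t$. Hence $N^2\ne0$ on $Q_t$. There is then a non-zero $e\in W_0H^2(X_t)$, and $e^n\in W_0H^{2n}(X_t)$ is non-zero by \S\ref{llv}. This proves item~1.

Since $h^{2,0}=1$, the operator $N$ has Jordan type $(3,1,\dots,1)$ on $Q_t$. So it belongs to an $\mathfrak{sl}_2$-triple with neutral element $2\theta$, where $\theta$ is a K3 element and $[\theta,N]=N$. On $S_t$ the eigenvalues of $2\theta$ are $\pm1$, so $S_t$ is a sum of two-dimensional representations of the triple. Therefore $\ker N=\mathrm{im}\,N$ on $S_t$, and the complexification of this space is $S_t(\theta)$. Finally $\ker N=S_t^T$ and $\mathrm{im}\,N=W_0S_t$.
\end{proof}

\begin{theorem}\label{thm-defect}
Let $X$ be a projective hyper-K\"ahler variety whose Beauville--Bogomolov form represents zero over $\QQ$. Then $\cD$ acts trivially on $H^{p,q}(X)$ for all $p\le2$ and all $q$.
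\end{theorem}

\begin{proof}
By Proposition~\ref{prop-flat} we may replace $X$ by the fibre given by Lemma~\ref{lem-pol}. We then form the families of \S\ref{ks} and \S\ref{homs} anew, for the polarisation $h'$. So we may assume that $Q$ is isotropic. Take $C\to B$ and $\theta$ as in Lemma~\ref{lem-curve}. By Proposition~\ref{prop-flat} again, it suffices to treat $X_t$. Fix $g\in\cD$.

Let $c\in\{0,1,2\}$ and $k=j+2c$. Take $\xi\in U^{j,k}$ and $u=u_1\otimes\dots\otimes u_j$ with $u_i\in S_t^T$. We claim that
\begin{equation}\label{eq-claim}
 g_t(\xi(u))=\xi(u).
\end{equation}

Let $\bar X$ be the model of Proposition~\ref{prop-fibre}, and let $\bar A$ be any model of the pull-back of $\cA$ to $C$. Choose a model of $\cA^j\times_C\cX$ on which the projections to $\bar X$ and to the $j$ copies of $\bar A$ are morphisms. All classes in \eqref{eq-cup} are $T$-invariant, so we can apply $g_0$ to that equation and use Lemma~\ref{lem-two}. The classes $\tilde\xi$ and $\omega$ are invariant under $\pi_1(C,t)$, so $g_0\tilde\xi=g_t\tilde\xi$ and $g_0\omega=g_t\omega=\omega$. The $u_i$ have degree one, so $g_0u=u$. We obtain
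\[
 (g_t\tilde\xi)\cup u=\omega\cup g_0(\xi(u)).
\]
Comparing with \eqref{eq-g} and using the K\"unneth formula, we find $g_t(\xi(u))=g_0(\xi(u))$.

The map $\xi$ is a morphism of variations of Hodge structures of bidegree $(c,c)$. So it is also a morphism of limit mixed Hodge structures of that bidegree. The class $u$ is rational and lies in $W_0\cap F^0$, hence $\xi(u)$ is rational and lies in $W_{2c}\cap F^c$. Corollary~\ref{cor-fixed} gives $g_0(\xi(u))=\xi(u)$. This proves \eqref{eq-claim}. By linearity it holds for all $\xi\in U^{j,k}\otimes\CC$ and $u\in S_t(\theta)^{\otimes j}$.

Now decompose $H^k(X_t,\CC)$ into irreducible representations of $\fg_t\otimes\CC$. Let $V$ be a summand with $V^{p,k-p}\ne0$ for some $p\le2$, and put $j=\ell(V)$. By \S\ref{level} we have $k=j+2c$ with $c\in\{0,1,2\}$. By Lemma~\ref{lem-rep} and complete reducibility, there is a $\xi\in U^{j,k}\otimes\CC$ with image $V$ that does not vanish on $S_t(\theta)^{\otimes j}$. So $g_t$ fixes a non-zero vector of $V$, by \eqref{eq-claim}. Since $g_t$ commutes with $\fg_t$ (\S\ref{llv}), it fixes all of $V$. The sum of these summands $V$ contains $H^{p,k-p}(X_t)$ for every $p\le2$.
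\end{proof}

\begin{corollary}\label{cor-abelian}
Items 1, 2 and 3 of Theorem~\ref{main} hold.
\end{corollary}

\begin{proof}
Let $M$ be the largest abelian submotive of $H^*(X)$, and let $R$ be the sum of the simple submotives that are not abelian. Then $H^*(X)=M\oplus R$. The space $M\otimes\CC$ consists of the invariants of $\cD$, and $R\otimes\CC$ is spanned by the images of the operators $g-1$ with $g\in\cD$.

By Theorem~\ref{thm-defect} and complex conjugation, $R^{p,q}=0$ if $p\le2$ or $q\le2$. The hard Lefschetz isomorphisms $H^{p,q}(X)\cong H^{2n-q,2n-p}(X)$ commute with $\cD$. So $R^{p,q}$ also vanishes if $p\ge2n-2$ or $q\ge2n-2$. This proves item~1.

It follows that $R$ is concentrated in degrees $6\le k\le4n-6$, and that its part of degree $6$ has type $(3,3)$. The transcendental part of $H^6(X)$, that is, the sum of the simple Hodge substructures not isomorphic to $\QQ(-3)$, therefore lies in $M$. A Hodge substructure of an abelian motive is a submotive, since a projector onto it is a Hodge class in an abelian motive. This proves item~2.

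If $n=2$, then $R=0$. If $n=3$, then $R$ has pure type $(3,3)$. It is stable under cup product with $H^2(X)$, because $\cD$ acts by algebra automorphisms that fix $H^2(X)$. As $R$ has no part of degree $8$, it is annihilated by $H^2(X)$. This proves item~3.
\end{proof}

\begin{corollary}\label{cor-hodge}
Let $P$ be a finite product of abelian varieties and of projective hyper-K\"ahler varieties whose Beauville--Bogomolov forms represent zero over $\QQ$. Then every Hodge class in $H^4(P)$ is motivated, and hence absolute Hodge. If the hyper-K\"ahler factors have dimension at most four, the same holds in every degree.
\end{corollary}

\begin{proof}
By the K\"unneth formula and Corollary~\ref{cor-abelian}, the motive $H^4(P)$ is abelian. Under the additional hypothesis, all of $H^*(P)$ is abelian. The assertions follow from \S\ref{motives}.
\end{proof}

\end{document}
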